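# Nonuniqueness in Calderón's problem for conductivities of bounded variation, and the sharp Sobolev exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$ we construct an infinite-dimensional family of uniformly elliptic scalar conductivities that belong to $W^{1,p}$ for every $p<2$ and have the same Dirichlet-to-Neumann map. Thus Calderón's uniqueness question has a negative answer in $BV$, and the recent $W^{1,2}$ uniqueness theorem of Chen, Jiang, Liu and Tao is sharp. We also show that unique continuation from open sets fails for uniformly elliptic scalar coefficients in $W^{1,p}$, $p<n-1$.

## 1. Introduction

Let $n\ge3$ and let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain. A *conductivity* is a measurable scalar function $\gamma>0$ with $\gamma,1/\gamma\in L^\infty$. Write $L_\gamma=-\operatorname{div}(\gamma\nabla\,\cdot\,)$, and call weak solutions of $L_\gamma u=0$ *$\gamma$-harmonic*. Calderón [2] asked whether $\gamma$ is determined by the Dirichlet-to-Neumann map $\Lambda_\gamma:u|_{\partial\Omega}\mapsto\gamma\partial_{\mathbf n}u|_{\partial\Omega}$.

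### Previous results

In the plane the answer is yes [1]. For $n\ge3$, uniqueness was proved for smooth [18], $C^1$ [9] and Lipschitz [3] conductivities, and then in $W^{1,n}$ [8, 4]. The best first-order result is uniqueness in $W^{1,2}$, in a recent preprint of Chen, Jiang, Liu and Tao [5, Theorem 1.4]. For Hölder classes see [5, 12].

OpenAI [16] constructed a bounded measurable counterexample for $n=3$. The most regular counterexamples so far lie in $W^{s,p}$ with $sp<1/2$ [5, Theorem 1.2].

The class $BV$, the standard model for discontinuous conductivities, lies in the gap between these results. Felisi and Rondi [6] proved that fully discrete reconstructions with total variation regularization converge to the set of conductivities of least variation that fit the data. They point out that the uniqueness theorem needed to identify the limit with the true conductivity is missing for $n\ge3$.

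### New results

**Theorem 1.** *Let $n\ge3$ and let $B_0\Subset\Omega$ be a ball. There are a conductivity*
$$\gamma\in\bigcap_{1\le p<2}W^{1,p}(\Omega),\qquad \gamma=1\ \text{outside }B_0,$$
*and an infinite-dimensional linear space $\mathcal W\subset H^1_0(\Omega)\cap L^\infty(\Omega)$ of functions vanishing outside $B_0$, such that*
$$\Lambda_{(1+w)^2\gamma}=\Lambda_\gamma\qquad\text{for all }w\in\mathcal W\text{ with }\|w\|_\infty<1 .$$

All these conductivities lie in $W^{1,p}\cap L^\infty$ for every $p<2$. So uniqueness fails in $BV$ and, by interpolation, in $W^{s,p}$ whenever $0<s<1$ and $sp<2$. Combining Theorem 1 with [5, Theorem 1.4], which is not used elsewhere in this paper, settles the first-order scale:

> For $n\ge3$, the Dirichlet-to-Neumann map determines conductivities in $W^{1,p}(\Omega)$ if and only if $p\ge2$.

**Corollary 2.** *On every polyhedral Lipschitz domain in $\mathbb R^n$, $n\ge3$, there is a conductivity $\sigma_0\in W^{1,1}$ with the following property. For sufficiently wide a priori ellipticity bounds, the scalar regularized reconstructions of [6, Theorem 5.1] stay at a positive $L^1$ distance from $\sigma_0$ as the noise level tends to zero.*

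**Theorem 3.** *For $n\ge3$ there is a conductivity $\gamma\in\bigcap_{p<n-1}W^{1,p}_{\rm loc}(\mathbb R^n)$, and a nonzero $\gamma$-harmonic function on a connected open set, which vanishes on a nonempty open subset.*

### The method

The last step of the proof uses the mechanism of [16]. If every solution is constant on the support of $L_\gamma w$, then multiplying $\gamma$ by $(1+w)^2$ is invisible. As in [16], the support is a Cantor set built from nested blocks. It needs positive capacity, hence dimension at least $n-2$. This is where the exponent $2$ comes from.

Each block needs a solution that vanishes on an open set. The constructions of Pliś [17], Miller [14] and [16] oscillate along a whole hypersurface at infinitely many scales, and give no bound on the variation. We instead change the conductivity only in sparse, very thin tubes.

Each tube carries a helical field that decays more slowly than the ambient field and radiates almost nothing (Section 3). Where this field dominates, a passive tube can imitate small active sources. These sources cancel the ambient field further out (Section 4), in the spirit of Kenig and Nadirashvili [11]. Section 2 realizes the tubes by scalar coefficients with uniform bounds. Section 5 makes a block work for arbitrary contents, so that only one solution per block has to be controlled.

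We write $\|\cdot\|_k$ for the $C^k$ norm, and $\partial^i$ for any derivative of order $i$. Cylindrical coordinates are $x=(y,t)\in\mathbb R^{n-1}\times\mathbb R$, $\rho=|y|$. Cutoffs take values in $[0,1]$.

## 2. From positive currents to scalar conductivities

The first lemma removes a small error in Ohm's law exactly. The proof is an iteration in the style of Nash [15] and Källén [10].

**Lemma 2.1.** *For every $k\ge1$ there is $m=m(k)\ge k$ such that, for all $B\ge1$ and $\eta>0$, the following holds with some $\varepsilon=\varepsilon(n,k,B,\eta)>0$.*

*Let $U$ be the $\eta$-neighbourhood of a compact set $K$. Suppose that $\sigma,\nabla u,J$ have $C^m(U)$ norms at most $B$, and that $\sigma,|\nabla u|\ge1/B$. Suppose that $R=J-\sigma\nabla u$ vanishes outside $K$ and $|R|\le\varepsilon$. Then there are $g,\varphi,Z$, compactly supported in $U$, with*
$$\operatorname{div}Z=0,\qquad J+Z=(\sigma+g)\nabla(u+\varphi),\qquad \|g\|_k+\|\nabla\varphi\|_k+\|Z\|_k\le\eta .$$

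*Proof.* Put $A=4k+8$ and $m=20A$. Say that $(\sigma,u,J)$ has *level* $\lambda$ if
$$\sigma,|\nabla u|\ge\frac1{2B},\qquad \|\sigma\|_i,\|\nabla u\|_i,\|J\|_i\le2B\lambda^i\ \ (0\le i\le m),\qquad |R|\le\lambda^{-A}.$$
Set $\mu=\lambda^{1.1}$, $\nu=\lambda^{1.2}$, $\varrho=\mu/\nu$ and $s=\lambda^{-A/2}$. For large $\lambda$ we construct $g,\varphi,Z$, supported within $C/\mu$ of $\operatorname{supp}R$, with $\operatorname{div}Z=0$ and
$$\begin{gathered}\|g\|_i+\|\nabla\varphi\|_i+\|Z\|_i\le C\lambda^{1-A/2}\nu^i\quad(i\le m),\\ |J+Z-(\sigma+g)\nabla(u+\varphi)|\le\lambda^{-5A/4}.\end{gathered}\tag{2.1}$$
This suffices. The increments are at most $C\lambda^{-3}$ in $C^k$, so we can iterate with $\lambda_{q+1}=\lambda_q^{5/4}$, starting from a large $\lambda_0$ and $\varepsilon=\lambda_0^{-A}$, and sum them.

Mollify $\sigma,u,R$ at scale $1/\mu$, using a compactly supported kernel whose moments of orders $1,\dots,m-1$ vanish. The results satisfy
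$$|\sigma-\bar\sigma|+|\nabla u-\nabla\bar u|+|R-\bar R|\le C(\lambda/\mu)^m=C\lambda^{-2A}.\tag{2.2}$$

In this proof, $f=O(\epsilon)$ means that $f(x,\theta)$ is a trigonometric polynomial in $\theta$ of bounded degree, with $|\partial_x^if|\le C_i\epsilon\mu^i$ for all $i$. Its mean in $\theta$ is $\langle f\rangle$. We regard $f$ as a function of $x$ by putting $\theta=\nu\bar u(x)$; then $\|f\|_i\le C_i\epsilon\nu^i$. Note that $\bar\sigma^{\pm1}$, $\nabla\bar u$ and $e=\nabla\bar u/|\nabla\bar u|^2$ are $O(1)$, and that $\bar R=O(s^2)$.

*Oscillating errors.* Let $Y=O(\epsilon)$ be a vector field with $\langle Y\rangle=0$. Let $\hat Y$ be its mean-zero primitive in $\theta$, and put $S=\nu^{-1}(\hat Y\otimes e-e\otimes\hat Y)$. Then
$$Y=(Y\cdot e)\nabla\bar u+\operatorname{div}\big[S(x,\nu\bar u)\big]-\operatorname{div}_xS .$$
The middle term is divergence free because $S$ is skew. The last term has mean zero and is $O(\epsilon\varrho)$. Repeating this $m$ times gives
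$$Y=c[Y]\nabla\bar u+Z[Y]+O(\epsilon\varrho^m),\qquad \operatorname{div}Z[Y]=0.\tag{2.3}$$
Here $c[Y]$ and $Z[Y]$ are $O(\epsilon)$ and linear in $Y$. They introduce no new $\theta$-frequencies and do not enlarge the support in $x$.

*The mean error.* For a mean-zero $\Phi=O(s(\mu\nu)^{-1/2})$, put
$$g_1=-\bar\sigma\nu\Phi_\theta-c[\bar\sigma\nabla_x\Phi],\qquad \mathcal Q(\Phi)=\langle g_1\nabla_x\Phi\rangle=-\bar\sigma\nu\langle\Phi_\theta\nabla_x\Phi\rangle+O(s^2\varrho).$$
The map $\mathcal Q$ is additive on functions with disjoint sets of frequencies. Take a cutoff $\chi=O(1)$ equal to $1$ on $\operatorname{supp}\bar R$ and supported within $1/\mu$ of it. Take distinct positive integers $k_l^\pm$, and set
$$\Phi=\sum_{l=1}^n\sum_\pm\Big(\frac{2}{k_l^\pm\mu\nu}\Big)^{1/2}\psi_l^\pm\cos(k_l^\pm\theta\mp\mu x_l),\qquad \psi_l^\pm=s\chi\pm\frac{\bar R_l}{4s\bar\sigma}.$$
Then
$$-\bar\sigma\nu\langle\Phi_\theta\nabla_x\Phi\rangle=\bar\sigma\sum_l\big((\psi_l^+)^2-(\psi_l^-)^2\big)e_l=\bar R,$$
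so $\bar R-\mathcal Q(\Phi)=O(s^2\varrho)$. Apply the same construction to this remainder, with $s\varrho^{1/2}$ in place of $s$ and new frequencies. After $m$ rounds the sum, again called $\Phi$, satisfies $\mathcal Q(\Phi)=\bar R+O(\varrho^m)$.

*The step.* Put $\varphi=\Phi(x,\nu\bar u)$ and
$$Y=g_1\nabla_x\Phi-\mathcal Q(\Phi),\qquad g_2=-g_1\nu\Phi_\theta-c[Y],$$
$$g=g_1+g_2,\qquad Z=Z[\bar\sigma\nabla_x\Phi]+Z[Y].$$
We have $\nabla\varphi=\nu\Phi_\theta\nabla\bar u+\nabla_x\Phi$. Also $g_1,\nabla\varphi=O(s\varrho^{-1/2})$ and $g_2=O(s^2/\varrho)$. By (2.3),
$$g_1\nabla\bar u+\bar\sigma\nabla\varphi=Z[\bar\sigma\nabla_x\Phi]+O(\varrho^m),\qquad g_1\nabla\varphi+g_2\nabla\bar u=\bar R+Z[Y]+O(\varrho^m).$$
The remaining product is $g_2\nabla\varphi=O(s^3\varrho^{-3/2})$. With (2.2), the new error is at most $C(\lambda^{-2A}+\lambda^{1-3A/2})$. This proves (2.1). ∎

We also use the theorem of Marino and Spagnolo [13]: *every symmetric uniformly elliptic matrix field on a bounded domain is the $G$-limit of scalar conductivities with common ellipticity bounds.* Recall that $G$-convergence is local, and implies weak $H^1$ convergence of solutions of Neumann problems [19].

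The constant in the next proposition does not depend on the length $L$.

**Proposition 2.2.** *There is $m_*$ such that, for every $B$, the following holds with some $C=C(n,B)$.*

*Let $\mathcal Z=\{\rho<1,\ |t|<L\}$, let $K\subset\{\rho\le\frac12,\ |t|\le L-2\}$ be compact, and let $E(t)>0$ have a $B$-Lipschitz logarithm. Let $u,J$ be smooth in $\mathcal Z$, with*
$$\begin{gathered}\operatorname{div}J=0,\qquad J=\nabla u\ \text{ off }K,\qquad J\cdot\nabla u\ge E^2/B\ \text{ on }K,\\ |\partial^i\nabla u|+|\partial^iJ|\le BE\quad(i\le m_*).\end{gathered}\tag{2.4}$$
*Then there are $\gamma,v\in C^1(\mathcal Z)$, with $\gamma-1$ and $v-u$ compactly supported in $\mathcal Z$, such that*
$$L_\gamma v=0,\qquad C^{-1}\le\gamma\le C,\qquad|\nabla\gamma|\le C,\qquad|\nabla v|\le CE .$$

*Proof.* Put $k=m(1)+4$ and $m_*=m(k)+2$.

*Step 1: cutting the cylinder into cells.* We make the current parallel to the gradient near each integer height in $[1-L,L-1]$. Translate and normalize so that this height is $0$ and $E(0)=1$. Write $J=(J^y,J^t)$ and $J-\nabla u=(R^y,R^t)$.

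Choose $\psi\in C_c^\infty(\mathbb R)$ with $\psi(s)=s$ on $[-2,2]$ and $-\eta\le\psi'\le1$. For small $\delta$, put
$$u_1=u+\delta\psi(t/\delta)R^t,\qquad P=\delta\psi(t/\delta)R^y,\qquad J_1=J-(\partial_tP,-\operatorname{div}_yP).$$
The changes are supported in $K\cap\{|t|<1/4\}$, and $\operatorname{div}J_1=0$. With $\psi'=\psi'(t/\delta)$,
$$J_1-\nabla u_1=(1-\psi')(J-\nabla u)+O(\delta),$$
$$J_1\cdot\nabla u_1=(1-\psi')\,J\cdot\nabla u+\psi'\big(|\nabla_yu|^2+(J^t)^2\big)+O(\delta).$$
Moreover $J\cdot\nabla u\le C(|\nabla_yu|+|J^t|)$. Choosing first $\eta$ and then $\delta$ small, we get $J_1\cdot\nabla u_1\ge c>0$ on a uniform neighbourhood of $K\cap\{|t|\le1\}$.

Let $\chi$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Then $R_1=\chi(t/\delta)(J_1-\nabla u_1)$ is $O(\delta)$. After dilation by $1/\delta$, the fields $\nabla u_1$ and $R_1$ are bounded in $C^{m(k)}$, uniformly in $\delta$. For a small $\delta=\delta(n,B)$, apply Lemma 2.1 at this scale to $(1,u_1,\nabla u_1+R_1)$. The triple $(1+g,\,u_1+\varphi,\,J_1+Z)$ has error $(1-\chi(t/\delta))(J_1-\nabla u_1)$, and retains the positivity.

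*Step 2: one cell.* We now have the following normalized data on each cell $\mathcal C=\{\rho<1,\ 0<t<1\}$:

- $\sigma,\nabla u,J$ are uniformly bounded in $C^k$, with $\frac12\le\sigma\le2$ and $\operatorname{div}J=0$;
- $J=\sigma\nabla u$ off a compact set $K'\subset\{\rho\le\frac12,\ \delta\le t\le1-\delta\}$;
- $J\cdot\nabla u\ge c$ on $K'$.

It suffices to find $\gamma,v\in C^1$, equal to $\sigma,u$ near $\partial\mathcal C$, with $L_\gamma v=0$ and a uniform bound on $\gamma^{\pm1},\nabla\gamma,\nabla v$.

Suppose there is no uniform bound. Choose data $(\sigma_i,u_i,J_i,K'_i)$ for which the bound $i$ cannot be achieved. Subtract constants from $u_i$ and pass to a subsequence. The functions then converge in $C^{k-1}$, and the sets in Hausdorff distance, to a limit $(\sigma,u,J,K')$.

Choose a smooth open set $O$ with $K'\subset O\Subset\mathcal C$ and $J\cdot\nabla u>0$ on $\bar O$. Let $N$ be a thin inner collar of $\partial O$ whose closure misses $K'$. The matrix
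$$\mathsf A=\sigma\Big(I-\frac{\nabla u\otimes\nabla u}{|\nabla u|^2}\Big)+\frac{J\otimes J}{J\cdot\nabla u}$$
is positive definite on $\bar O$, satisfies $\mathsf A\nabla u=J$, and equals $\sigma I$ on $N$.

By [13] and locality, there are scalar $\gamma_l$ on $O$, equal to $\sigma$ on $N$, such that the $\gamma_l$-harmonic functions $v_l$ with boundary flux $J\cdot\mathbf n$ converge to $u$ in $L^2(O)$. Here $v_l$ has the same mean as $u$ on each component. By a further approximation almost everywhere, we may take $\gamma_l\in C^1$. Interior estimates give $v_l\to u$ in $C^{k-1}_{\rm loc}(N)$.

Take a cutoff $\zeta\in C_c^\infty(O)$ equal to $1$ near $O\setminus N$, and put
$$\gamma=\zeta\gamma_l+(1-\zeta)\sigma_i,\qquad v=\zeta v_l+(1-\zeta)u_i .$$
For large $i$, the function $f=\operatorname{div}(\gamma\nabla v)$ is supported in a fixed compact subset of $N$. It tends to $0$ in $C^{k-3}$ as $l,i\to\infty$. Its integral over each component of $N$ is zero, because $J$ and $J_i$ have zero flux through every closed hypersurface in the convex set $\mathcal C$.

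Hence $f=\operatorname{div}F$, where $F$ is supported in a fixed compact subset of $N$ and tends to $0$ in $C^{m(1)}$. Fix $l$ large. For all large $i$, Lemma 2.1 applies near that compact set to $(\gamma,v,\gamma\nabla v-F)$. It produces a solution with bounds independent of $i$, a contradiction. ∎

## 3. The field of one tube

Put $\xi=y_1+iy_2$. A *profile* is a function $G(\rho,t)$, regarded as a function on $\mathbb R^{n+1}\times\mathbb R$ that is radial in the first variable. Its Laplacian there is $\mathcal LG=G_{\rho\rho}+n\rho^{-1}G_\rho+G_{tt}$. On $\mathbb R^n$,
$$\Delta(\xi G)=\xi\,\mathcal LG .$$

For large $T$ define
$$a(t)=\exp\Big(\frac T{6400}-t-\frac{100t^2}T+i\alpha t\Big),\qquad\alpha=1050 .$$
For real $|t|\le T/2$ and $0\le v\le T/2$,
$$\begin{gathered}|(\log|a|)'|\le101,\qquad|a(t)|\le e^{T/100},\qquad|a(\pm T/3)|\le e^{-10T},\\ |a(t+iv)|\le|a(t)|e^{-1000v}.\end{gathered}\tag{3.1}$$
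For $|t|\le T/400$ we also have $(\log|a|)'\le-\frac12$.

Fix a smooth positive radial function $k$ on $\mathbb R^{n+2}$, equal to the harmonic function $|\cdot|^{-n}$ outside the unit ball. For $0<r<1$ put $k_r=r^{-n}k(\cdot/r)$ and
$$G_r(\rho,t)=\int_{-T/3}^{T/3}a(s)\,k_r(\rho,t-s)\,ds,\qquad\kappa(\rho)=\int_{\mathbb R}k_r(\rho,s)\,ds .$$
Then $\kappa\asymp(\rho+r)^{1-n}$, and $\mathcal L\kappa=0$ for $\rho\ge r$. Also $\mathcal LG_r=0$ outside $\{\rho\le r,\ |t|\le T/3+r\}$.

**Lemma 3.1.** *Put $d(s)=(\rho^2+(t-s)^2)^{1/2}$. The constants below are independent of $T$, and $C$ is independent of $r$.*

*(a) If $d(s)\ge1$ for all $|s|\le T/3$, then*
$$|\xi G_r|\le C\int_{-T/3}^{T/3}|a(s)|\,e^{-500\min(d(s),T)}\,ds+Ce^{-10T}.$$

*(b) For $\rho\le1$ and $|t|\le0.4T$,*
$$|\partial^iG_r|\le C_{i,r}\big(|a(t)|+e^{-10T}\big),\qquad|\partial^i\mathcal LG_r|\le C_{i,r}|a(t)|.$$

*(c) For $\rho\le1$, $|t|\le T/400$ and $i=0,1$,*
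$$|\partial_t^i(G_r-\kappa a)|\le C(\rho+r)\,\kappa\,|a(t)|.$$

*Proof.* Let $I\subset[-T/3,T/3]$ be an interval on which $d\ge1$. Deform it to the curve $s+\frac i2\min(d(s),T)$, with vertical segments at the ends. At a point $s+iv$ of the region swept out,
$$\operatorname{Re}\big(\rho^2+(t-s-iv)^2\big)=d(s)^2-v^2\ge\tfrac34d(s)^2 .$$
Cauchy's theorem and (3.1) give
$$\Big|\int_Ia\,d^{-n}\,ds\Big|\le C\int_I|a|\,e^{-500\min(d,T)}d^{-n}\,ds+C\sum_{s\in\partial I}|a(s)|\,d(s)^{-n}.\tag{3.2}$$
The same bound holds with $a'$ on the left, since $|a'|\le C|a|$ in this region. Part (a) follows because $|\xi|\le d$.

For $\rho\le2$ and $|t|\le T/2$, (3.1) and (3.2) show that the range $|s-t|\ge1$ contributes $O(|a(t)|+e^{-10T})$ to $G_r$. The range $|s-t|\le1$ contributes at most $C_r|a(t)|$. The bound on $\partial^i\mathcal LG_r$ holds because $\mathcal Lk_r\in C_c^\infty$. Interior elliptic estimates now give (b).

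For (c), write $a(s)=a(t)+O(|s-t||a(t)|)$ in the range $|s-t|\le1$, and use
$$\int|s|\,k_r(\rho,s)\,ds\le C(\rho+r)^{2-n},\qquad\int_{|s|\ge1}k_r(\rho,s)\,ds\le C .$$
For $i=1$, integrate by parts and argue in the same way with $a'$. ∎

An *ambient profile with tolerance $\varepsilon$* is a real profile $H$ on $\{\rho\le1,\ |t|\le0.4T\}$, smooth for $t\ne0$, such that $b(t)=H(0,t)$ is positive and continuous, and
$$b(0)=1,\qquad|b'/b+1|\le\varepsilon,\qquad|\partial^iH|\le C_i\,b\quad(t\neq0).$$
The $C_i$ are fixed constants; in Section 4 they depend only on $n$. Put
$$E=b+|a|,\qquad\mathcal Z=\{\rho<1,\ |t|<0.4T\}.$$

**Proposition 3.2.** *There are $r,\varepsilon_*,B>0$ with the following property. For $T\ge1/\varepsilon_*$ and every ambient profile $H$ with tolerance $\varepsilon_*$, there is a smooth $W$ on $\mathbb R^n$, equal to $\operatorname{Re}(\xi G_r)$ outside $\{\rho\le\frac12,\ |t|\le T/3\}$, for which the following holds.*

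*Let $w$ be a smooth function on $\mathcal Z$, and $F$ a smooth vector field supported in $\{\rho\le r,\ |t|\le T/3\}$. Assume that*
$$\begin{gathered}\Delta w=\Delta W+\operatorname{div}F,\\ |\partial^i(w-W-y_1H)|+|\partial^iF|\le\varepsilon_*E\qquad(i\le m_*+1,\ t\ne0).\end{gathered}\tag{3.3}$$
*Then $u=w$ satisfies the hypotheses of Proposition 2.2, with constant $B$, for some $J$ and $K$.*

*Proof.* Let $\delta$ be small, and put $R=\delta^2$, $r=R^3$, $\nu_*=R^{n+1}$. We choose $\varepsilon_*$ last. Constants in $O(\cdot)$, and those written $C$, do not depend on $\delta$.

*Definition of $W$.* The ratio $\nu=|a|/b$ satisfies
$$\log\nu(0)=T/6400,\qquad(\log\nu)'=-200t/T+O(\varepsilon_*).$$
So $\nu\ge e^{cT}$ for $|t|\le T/1000$, and $\nu\le e^{-cT}$ for $|t|\ge T/500$. In the two intervals between, $\nu$ is monotone and $|(\log\nu)'|\le1$. Choose $t_-<0<t_+$ in $(2\pi/\alpha)\mathbb Z$ with $\nu(t_\pm)\in[\nu_*,2\nu_*]$. Put $I_0=(t_-+\delta,\,t_+-\delta)$. Since $\kappa\asymp(\rho+r)^{1-n}$,
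$$\begin{aligned}b&\le CR^2\kappa|a|&&\text{if }t\in[t_-,t_+],\ \rho\le2r,\\ \kappa|a|&\le CR^2b&&\text{if }t\notin I_0,\ \rho\ge R.\end{aligned}\tag{3.4}$$

We remove the twisting of $a$ outside $[t_-,t_+]$. Let $\tilde a=|a|e^{i\vartheta}$ be smooth, equal to $a$ on $I_0$ and to $|a|$ outside $[t_-,t_+]$. On the two transition intervals, obtain $\vartheta$ by multiplying $\alpha(t-t_\pm)$ by a cutoff at scale $\delta$. There $\vartheta=O(\delta)$, $\vartheta'=O(1)$ and $\vartheta''=O(1/\delta)$.

Let $\zeta$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\omega(t)$ be a cutoff with bounded derivatives, equal to $1$ for $|t|\le T/400$ and to $0$ for $|t|\ge T/400+1$. Define
$$G_c=G_r+(\tilde a-a)\,\kappa\,\zeta(\rho/R)\,\omega,\qquad W=\operatorname{Re}(\xi G_c),\qquad\Psi=\mathcal LG_c .$$
Then $\Psi$ is supported in
$$K=\{|t|\le T/3+1\}\cap\Big(\{\rho\le2r\}\cup\{\rho\le2R,\ t\notin I_0\}\Big).$$

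*The current.* Let $X=y_1\partial_{y_2}-y_2\partial_{y_1}$, so that $X\xi=i\xi$ and $|X|=|\xi|$. With $\psi=\omega\operatorname{Im}(\xi\tilde a)$, put
$$J_1=-\operatorname{Im}(\xi\Psi)\,X,\qquad J_2=\zeta(\rho/r)\big(\psi_tX-(X\psi)e_t\big),$$
$$J=\nabla w-F+J_1+MJ_2,$$
where $M$ will depend on $\delta$. We have $\operatorname{div}J_1=-\Delta W$ and $\operatorname{div}J_2=0$. Thus $\operatorname{div}J=0$, and $J=\nabla w$ off $K$. The derivative bounds in (2.4) follow from Lemma 3.1(b) and (3.3).

Put $G=H+G_c$ and $u=\operatorname{Re}(\xi G)$. By (3.3), it remains to prove that
$$(\nabla u+J_1+MJ_2)\cdot\nabla u\ge c_\delta E^2\quad\text{on }K\setminus\{t=0\}.\tag{3.5}$$
For $|t|\ge T/400$ this is immediate. There $\nabla W,J_1,J_2$ are at most $C_\delta e^{-cT}b$, while $\partial_{y_1}(y_1H)=(1+O(R))b$.

*Positivity for $|t|\le T/400$.* Put $N=b+\kappa|a|$, so that $N_t\le-N/2$. By Lemma 3.1(c) and (3.4), on $K$ we have
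$$G=b+\kappa\tilde a+O(\delta)N,\qquad G_t=b'+\kappa\tilde a'+O(\delta)N .\tag{3.6}$$
At each point of $K$, either $b=O(\delta)N$, or the phase of $\tilde a$ is $O(\delta)$. In both cases,
$$|G|=(1+O(\delta))N,\qquad|G_t|\le CN,\qquad\operatorname{Re}(G_t/G)\le-\tfrac13 .$$
Since $Xu=-\operatorname{Im}(\xi G)$ and $u_t=\operatorname{Re}(\xi G_t)$, it follows that
$$|\xi|N\le C(|Xu|+|u_t|)\le C|\nabla u|.\tag{3.7}$$
Differentiating in $y_1,y_2$ also gives $|\nabla u|\ge|G|-C_\delta|\xi|N$. Together, these bounds give $|\nabla u|\ge c_\delta E$.

For $\rho\ge r$ we have
$$\Psi=(\tilde a-a)''\,\kappa\,\zeta(\rho/R)+(\tilde a-a)\,\mathcal L\big(\kappa\,\zeta(\rho/R)\big).$$
The second term is supported in $\{\rho\ge R,\ t\notin I_0\}$, and is $O(R^{-2}\kappa|a|)=O(b)$ by (3.4). Hence $|\Psi|\le CN/\delta$. Using $|\xi|\le2\delta^2$ and (3.7),
$$|J_1\cdot\nabla u|\le|\xi|^2|\Psi||\nabla u|\le C\delta|\nabla u|^2\le\tfrac12|\nabla u|^2\qquad(\rho\ge r).$$
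For $\rho\le r$ we have $|\Psi|\le C_\delta|a|$, and therefore
$$|J_1\cdot\nabla u|\le|\xi||\Psi||Xu|\le C_\delta|\xi|^2|a|N.\tag{3.8}$$

Finally, $J_2\cdot\nabla u=\zeta(\rho/r)\,\mathcal P$, where
$$\mathcal P=-\operatorname{Im}(\xi\tilde a')\operatorname{Im}(\xi G)-\operatorname{Re}(\xi\tilde a)\operatorname{Re}(\xi G_t).$$
Let $\rho\le2r$. By (3.4) and (3.6), up to an error $O(\delta)|\xi|^2|a|N$,
$$\mathcal P=\begin{cases}-\kappa\,|\xi|^2\,|a|\,|a|',&t\in[t_-,t_+],\\ -y_2^2\,|a|'N-y_1^2\,|a|N_t,&t\notin[t_-,t_+].\end{cases}$$
Since $|a|'\le-|a|/2$ and $N_t\le-N/2$, we obtain $\mathcal P\ge\frac13|\xi|^2|a|N$.

Fix $\delta$ small enough for these estimates. Then choose $M$ so large that $MJ_2\cdot\nabla u$ absorbs (3.8). The left side of (3.5) is now at least $\frac12|\nabla u|^2$, which proves (3.5). ∎

## 4. The shield

Let $D$ be a compact convex body with smooth boundary. Put $z=\operatorname{dist}(\cdot,D)$ and $D_\theta=\{z\le\theta\}$. Call a function *neutral* if it is harmonic near infinity and is $O(|x|^{1-n})$.

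**Proposition 4.1.** *There are a nonzero neutral function $V$, harmonic outside $D$, and constants $\varepsilon_0,C_0,C_p>0$, for which the following holds.*

*Let $\gamma_0$ be any conductivity equal to $1$ outside $D_{1/4}$. Let $w_0\in H^1_{\rm loc}(\mathbb R^n)$ be neutral and harmonic outside $D_{1/4}$, with $|w_0-V|\le\varepsilon_0$ for $z\ge\frac12$. Then there are a conductivity $\gamma$, equal to $\gamma_0$ outside $\{\frac12<z<1\}$, and $w\in H^1(\mathbb R^n)$, such that*
$$L_\gamma w=L_{\gamma_0}w_0,\qquad w=0\ \text{outside }D_1 .$$
*Outside $D_{1/4}$ we have $C_0^{-1}\le\gamma\le C_0$ and $\|\nabla\gamma\|_{L^p}\le C_p$ for every $p<n-1$.*

### 4.1. Layers, rays and fields

For $j\ge j_0$ put
$$z_j=1-1/j,\qquad\tau_j=\lfloor e^{\sqrt j}\rfloor,\qquad T_j=\tau_j/j^2,\qquad\ell_j=j^{-4}.$$
Then $T_{j+1}/T_j\to1$, and every fixed power of $\tau_j$ is $e^{o(T_j)}$. All $o(\cdot)$ terms refer to $j\to\infty$, and are uniform in $j_0,\gamma_0,w_0$. We take $j_0$ so large that the estimates below hold for all $j\ge j_0$.

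Define amplitudes by $\beta_{j_0}=1$ and
$$\beta_{j+1}=\beta_j(z_j/z_{j+1})^{\tau_{j+1}}=\beta_je^{-(1+o(1))T_j}.$$
The ratio test shows that $\sum_j\beta_je^{CT_j}<\infty$ for every $C$.

Choose increasing maximal $\ell_j$-separated sets $\mathcal N_j\subset\partial D$. They have $O(j^{4(n-1)})$ points. For each $q\in\bigcup_j\mathcal N_j$, fix Euclidean coordinates $(y^q,s^q)$ centred at $q$, with last axis along the outer normal. Write $p_q(s)=q+s\mathbf n(q)$. By convexity, for $s,s'\ge0$,
$$\begin{gathered}|p_q(s)-p_{q'}(s')|\ge\max(|s-s'|,|q-q'|),\\ |p_q(s)-q'|^2\ge s^2+|q-q'|^2 .\end{gathered}\tag{4.1}$$

For $q\in\mathcal N_j$, the *tube coordinates* are $(y,t)=\tau_j(y^q,\,s^q-z_j)$. The *tube* $(j,q)$ is the set $\mathcal Z$, with $T=T_j$, in these coordinates. The tubes are pairwise disjoint and lie in $\{\frac12<z<1\}$. In tube coordinates we measure potentials in units of $\beta_j/\tau_j$, and vector fields in units of $\beta_j$.

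Let $Z_m(\rho,s)$ be the multiple of $\partial_s^{m-n}(\rho^2+s^2)^{-n/2}$ that satisfies $Z_m(0,s)=s^{-m}$ for $s>0$. Then $\mathcal LZ_m=0$ away from the origin. Since a Gegenbauer polynomial attains its maximum modulus on $[-1,1]$ at $1$,
$$|Z_m(\rho,s)|\le(\rho^2+s^2)^{-m/2}.\tag{4.2}$$
Define the neutral functions
$$V_j=\beta_jz_j^{\tau_j}\sum_{q\in\mathcal N_j}y_1^q\,Z_{\tau_j}(|y^q|,s^q).$$
They are harmonic outside $D$, and
$$|V_j|\le\beta_je^{o(T_j)}(z_j/z)^{\tau_j-1}.\tag{4.3}$$

On the tube $(j,q)$, take the $q$-term of $V_j$ for $t\le0$ and the $q$-term of $V_{j+1}$ for $t>0$. In tube coordinates this function is $y_1H$, where
$$b(t)=H(0,t)=\Big(\frac{z_j}{z_j+t/\tau_j}\Big)^{m},$$
with $m=\tau_j$ and $m=\tau_{j+1}$ respectively. By (4.2) and interior estimates in $\mathbb R^{n+2}$, $H$ is an ambient profile with tolerance $o(1)$.

Let $W_j$ be the sum, over $q\in\mathcal N_j$, of the corresponding fields $W$ of Proposition 3.2, in the original units. It is neutral, and harmonic outside the tubes of layer $j$. A point with $|z-z_j|\ge0.4j^{-2}$ has $d(s)\ge T_j/15$ for each of these tubes. So Lemma 3.1(a) gives
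$$|W_j|\le\beta_je^{-3T_j}\qquad\text{for }|z-z_j|\ge0.4j^{-2}.\tag{4.4}$$

### 4.2. Two lemmas

Put $S_j(\theta)=\{|z-z_j|\le\theta j^{-3}\}$. The first lemma says that sources inside the tubes can switch on any outgoing field, at small exponential cost.

**Lemma 4.2.** *Let $h$ be neutral and harmonic in $\{z>z_j-\frac12j^{-2}\}$, with $|h|\le A$ on $S_j(4)$. There is a smooth vector field $F$, supported in $S_j(3)$ and within $r/\tau_j$ of the rays $p_q$, $q\in\mathcal N_j$, such that the Newtonian potential $P=\Delta^{-1}\operatorname{div}F$ satisfies*
$$\|F\|_{m_*+1}+\|P\|_{m_*+1}\le Ae^{o(T_j)},\qquad|P-h\mathbf 1_{\{z>z_j\}}|\le Ae^{-4T_j}\ \text{ outside }S_j(4).$$

*Proof.* Let $\chi(z)$ increase from $0$ to $1$ across $S_j(1)$, and put $f=\Delta(\chi h)$. Then $f$ is supported in $S_j(1)$, $|f|\le Cj^6A$, $\int f=0$ and $\chi h=\Delta^{-1}f$.

For $\phi$ harmonic near $S_j(3)$, put $M(\theta)=\sup_{S_j(\theta)}|\nabla\phi|$. Since $S_j(1)$ has bounded intrinsic diameter,
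$$\Big|\int f\phi\Big|\le Cj^6A\,M(1).$$
Let $Y$ be the union of the closed balls of radius $r/(2\tau_j)$ centred at the points of the rays in $S_j(2)$. Put $M_Y=\sup_Y|\nabla\phi|$.

Every point of $S_j(2)$ is within $L\ell_j$ of a point of a ray with the same value of $z$, where $L=L(D)$. Apply the three-spheres inequality to $\nabla\phi$ about that point, with radii $r/(2\tau_j)$, $2L\ell_j$ and $4L\ell_j$. For $\theta\le2$ this gives
$$M(\theta)\le CM_Y^{\omega}\,M(\theta+4L/j)^{1-\omega},\qquad\omega=\frac{\log2}{\log(8L\ell_j\tau_j/r)}\ge\frac1{2\sqrt j}.$$
Iterating $\lfloor j/(4L)\rfloor$ times,
$$M(1)\le C^{1/\omega}M_Y^{1-\eta}M(3)^\eta,\qquad\eta=(1-\omega)^{\lfloor j/(4L)\rfloor}\to0 .$$
Now use $M_Y^{1-\eta}M(3)^\eta\le\epsilon^{-\eta/(1-\eta)}M_Y+\epsilon M(3)$ with $\epsilon=e^{-5T_j}$. We obtain
$$\Big|\int f\phi\Big|\le Ae^{o(T_j)}M_Y+Ae^{-4.5T_j}M(3).$$
By the Hahn–Banach theorem, there is a vector measure $\mathfrak m$ on $Y$, of mass at most $Ae^{o(T_j)}$, such that
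$$\Big|\int f\phi+\int\nabla\phi\cdot d\mathfrak m\Big|\le Ae^{-4.5T_j}M(3)$$
for all such $\phi$.

Let $F$ be the radial mollification of $\mathfrak m$ at scale $r/(2\tau_j)$. The norm bounds follow. For the last assertion, take for $\phi$ the Newtonian kernel with pole outside $S_j(4)$. Then $M(3)\le Cj^{3(n-1)}$, and $\int\nabla\phi\cdot F=\int\nabla\phi\cdot d\mathfrak m$ by the mean value property. ∎

The second lemma accounts for scattering by the medium $\gamma_0$.

**Lemma 4.3.** *Let $h$ be smooth on $\mathbb R^n$ and harmonic in $D_{1/2}$. There is a neutral $s\in H^1_{\rm loc}$, harmonic outside $D_{1/4}$, with*
$$\operatorname{div}\big(\gamma_0\nabla(h+s)\big)=\Delta h,\qquad\sup_{z\ge1/2}|s|\le C\sup_{D_{1/2}}|h|.$$
*The constant $C$ is independent of $\gamma_0$. Also $\|\nabla s\|_{L^2}\le C(\gamma_0)\sup_{D_{1/2}}|h|$.*

*Proof.* Take a cutoff $\chi$ equal to $1$ on $D_{0.3}$ and supported in $D_{0.4}$. Solve $\operatorname{div}(\gamma_0\nabla s')=\Delta(\chi h)$ in $\dot H^1(\mathbb R^n)$, and put $s=s'-\chi h$. The source has integral zero, is supported in $\{0.3\le z\le0.4\}$, and is bounded by $C\sup_{D_{1/2}}|h|$.

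The energy identity and the Sobolev inequality in $\mathbb R^n\setminus D_{1/4}$, where $\gamma_0=1$, give
$$\int\gamma_0|\nabla s'|^2\le C\sup_{D_{1/2}}|h|^2 .$$
The same Sobolev inequality and the mean value property give the pointwise bound. ∎

### 4.3. Proof of Proposition 4.1

Take $V=V_{j_0}$, $\varepsilon_0=e^{-T_{j_0}}$ and $w_{j_0}=w_0$.

*Cancelling the field.* We construct neutral functions $w_j$ such that
$$w_j\text{ is harmonic and }|w_j-V_j|\le\beta_je^{-T_j}\quad\text{in }\{z>z_j-\tfrac12j^{-2}\}.\tag{4.5}$$
Given $w_j$, apply Lemma 4.2 to $h=V_{j+1}-w_j$. By (4.3) we can take $A=\beta_je^{o(T_j)}$. Call the results $F_j$ and $P_j$. Apply Lemma 4.3 to $W_j+P_j$ to get $s_j$, and put
$$w_{j+1}=w_j+W_j+P_j+s_j .$$
By (4.4) and the two lemmas, $|s_j|\le C\beta_je^{-3T_j}$ for $z\ge\frac12$, and
$$\begin{aligned}|w_{j+1}-w_j|&\le C\beta_je^{-3T_j}&&\text{for }\tfrac12\le z\le z_j-0.4j^{-2},\\ |w_{j+1}-V_{j+1}|&\le C\beta_je^{-3T_j}&&\text{for }z\ge z_j+0.4j^{-2}.\end{aligned}\tag{4.6}$$
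The second line gives (4.5) for $j+1$.

Since $\|W_j+P_j\|_1\le\beta_je^{T_j}$, the sequence converges in $H^1_{\rm loc}$ to a function $w_\infty$. By (4.3) and (4.6), $w_\infty=0$ outside $D_1$. Moreover,
$$\operatorname{div}(\gamma_0\nabla w_\infty)=\operatorname{div}(\gamma_0\nabla w_0)+\sum_j(\Delta W_j+\operatorname{div}F_j),\tag{4.7}$$
and each added source is compactly supported in the tubes of its layer.

*The field in a tube.* We check (3.3) for $w_\infty$ and $F_j$ on the tube $(j,q)$, with $T=T_j$. The equation in (3.3) follows from (4.7). By (4.5) and (4.6), in the slab $\{|z-z_j|<\frac12j^{-2}\}$,
$$w_\infty=V_j+W_j+P_j+e_j,\qquad e_j\text{ harmonic},\quad|e_j|\le2\beta_je^{-T}.$$
We work in tube coordinates, where $E\ge b\ge e^{-T/2}$. For harmonic errors, pointwise bounds on the tube enlarged by one unit imply the required derivative bounds. In particular $e_j=o(E)$.

Consider first the other rays $q'\ne q$. By (4.1) and (4.2), their terms in $V_j$ (for $t\le1$) and in $V_{j+1}$ (for $t\ge-1$) sum to at most
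$$C\tau_j\,j^{4(n-1)}e^{-c\tau_j\ell_j^2}\,b(t)=o(E).$$
For their terms in $W_j$, (4.1) gives $d(s)\ge\max(|s-t|,\tau_j\ell_j)-2$. By Lemma 3.1(a) and (3.1), these terms sum to at most
$$Cj^{4(n-1)}\big(|a(t)|e^{-250\tau_j\ell_j}+e^{-10T}\big)=o(E).$$

It remains to compare $V_j+P_j$ with $y_1H$, and to bound $F_j$.

- If $|t|\ge5T/j$, we are outside $S_j(4)$. There $F_j=0$. By Lemma 4.2 and (4.5), $V_j+P_j$ equals $V_j$ for $t<0$ and $V_{j+1}$ for $t>0$, up to a harmonic error $O(\tau_je^{-T})=o(E)$.
- If $|t|\le5T/j$, then $E\ge|a|\ge e^{T/7000}$. The functions $V_j,P_j,y_1H,F_j$ and their derivatives up to order $m_*+1$ are $e^{o(T)}$, hence $o(E)$.

This proves (3.3).

*Removing the sources.* Propositions 3.2 and 2.2 give a pair $(\gamma,v)$ in each tube. Put $w=v$ in the tubes, and $(\gamma,w)=(\gamma_0,w_\infty)$ elsewhere. The changes $v-w_\infty$ have disjoint compact supports and gradients at most $C\beta_je^{T_j}$, so their sum converges in $H^1$.

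In each tube, $\gamma\nabla v-\nabla w_\infty$ is compactly supported and has divergence $-\Delta w_\infty$. Summing over the tubes and using (4.7) gives $L_\gamma w=L_{\gamma_0}w_0$.

The ellipticity bounds are those of Proposition 2.2. A tube of layer $j$ has volume at most $C\tau_j^{1-n}$, and $|\nabla\gamma|\le C\tau_j$ in it. The changes of conductivity are therefore summable in $W^{1,p}$:
$$\int_{z>1/4}|\nabla\gamma|^p\le C\sum_jj^{4(n-1)}\tau_j^{\,p+1-n}<\infty\qquad(p<n-1).\qquad∎$$

## 5. Shielding a pair of sources

**Proposition 5.1.** *Let $Q$ be a closed box, and let $Q_+,Q_-$ be disjoint closed boxes in its interior. There are constants $C_0,C_p$ and a neighbourhood $U$ of $Q_+\cup Q_-$ with the following property.*

*Given any conductivities $\gamma_\pm$ on $Q_\pm$ and any bounded probability densities $\mu_\pm$ supported in $Q_\pm$, there is a conductivity $\gamma$ on $\mathbb R^n$ such that:*

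1. *$\gamma=\gamma_\pm$ on $Q_\pm$, and $\gamma=1$ on $U\setminus(Q_+\cup Q_-)$, near $\partial Q$, and outside $Q$.*
2. *Outside $Q_+\cup Q_-$ we have $C_0^{-1}\le\gamma\le C_0$ and $\|\nabla\gamma\|_{L^p}\le C_p$ for all $p<n-1$.*
3. *The equation $L_\gamma w=\mu_+-\mu_-$ has an $H^1$ solution with compact support in the interior of $Q$.*

*Proof.* Choose a smooth convex body $D\subset\operatorname{int}Q$ that contains $Q_\pm$ in its interior. After a dilation, $D_1\subset\operatorname{int}Q$. Take $V$ and $\varepsilon_0$ from Proposition 4.1.

We will construct a number $I>0$ and a smooth conductivity $\gamma_c$, equal to $1$ near $Q_\pm$ and outside $D_{1/4}$. Both will be independent of $\gamma_\pm$ and $\mu_\pm$. Let $\gamma_0$ equal $\gamma_\pm$ on $Q_\pm$ and $\gamma_c$ elsewhere. Let $w_0\in\dot H^1(\mathbb R^n)$ solve
$$L_{\gamma_0}w_0=I(\mu_+-\mu_-).$$
This function is neutral. By Proposition 4.1, it suffices to arrange that $|w_0-V|\le\varepsilon_0$ for $z\ge\frac12$. Fix $\eta>0$ and put $\mathcal U=\mathbb R^n\setminus D$.

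*Step 1: point charges.* Let $\chi(z)$ equal $0$ for $z\le0.1$ and $1$ for $z\ge0.2$. Then $f=-\Delta(\chi V)$ is nonzero and has integral zero. Take a grid of cubes of side $2\varrho$ with centres $x_i$. Let $q_i$ be the integral of $f$ over the $i$th cube.

Let $\Gamma$ be the radial function supported in $\bar B_\varrho$ with $-\Delta\Gamma=\delta_0-|B_\varrho|^{-1}\mathbf 1_{B_\varrho}$. Put
$$g=\chi V+\sum_iq_i\Gamma(\cdot-x_i),\qquad\text{so that}\qquad-\Delta g=\sum_iq_i\delta_{x_i}+e .$$
The function $e$ is bounded independently of $\varrho$, and has mean zero on each cube. For small $\varrho$, Poincaré's inequality gives
$$\Big|\int e\phi\Big|\le\eta\|\nabla\phi\|_{L^2(\mathcal U)}.\tag{5.1}$$
Also $g=0$ on $D$, $g=V$ outside $D_{1/4}$, and
$$I:=\sum_{q_i>0}q_i=-\sum_{q_i<0}q_i>0 .$$

For large $M$, the set $\{|g|\ge M\}$ is a disjoint union of small smooth star-shaped neighbourhoods $K_i$ of the points $x_i$ with $q_i\neq0$. The truncation $g_M=\max(-M,\min(g,M))$ is Lipschitz, and
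$$-\Delta g_M=\sum_i\nu_i+e .$$
Here $\nu_i$ is a signed measure of total mass $q_i$, with bounded densities on $K_i$ and on $\partial K_i$.

*Step 2: wires.* Join $Q_\pm$ to the points $x_i$ with $\pm q_i>0$ by polygonal arcs in the interior of $D_{1/4}$. Do this so that the two resulting connected sets, including their $K_i$, are disjoint.

Since $n\ge3$, the arcs have zero $H^1$ capacity. There are therefore Lipschitz cutoffs $\zeta_\pm$, supported in small disjoint neighbourhoods of the two sets, that equal $1$ near $Q_\pm$ and its arcs and have arbitrarily small $H^1(\mathcal U)$ norm. Thus we can arrange that
$$v=g_M+\sum_\pm\zeta_\pm(\pm M-g_M)$$
satisfies
$$\|\nabla(v-g_M)\|_{L^2(\mathcal U)}\le\eta .\tag{5.2}$$
We have $v=V$ outside $D_{1/4}$. Also $v=\pm M$ on a connected open set $E_\pm\Subset\operatorname{int}D_{1/4}$ that contains $Q_\pm$ and the interiors of the corresponding $K_i$.

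Choose closed boxes $Q_\pm\Subset Q'_\pm\Subset Q''_\pm\Subset E_\pm\cap\operatorname{int}D$. The open sets $E'_\pm=E_\pm\setminus Q'_\pm$ are connected. Fix a radial mollifier $\varpi$ whose radius is less than the distance from $\partial Q''_\pm$ to the complement of $E'_\pm\cap D$.

For any probability measures $\pi_\pm$ on $\partial Q''_\pm$, the trace and Poincaré inequalities give
$$\Big|I\int\phi\,\big(\varpi*(\pi_+-\pi_-)\big)-\sum_i\int\phi\,d\nu_i\Big|\le C_*\|\nabla\phi\|_{L^2(E'_+\cup E'_-)},\tag{5.3}$$
with $C_*$ independent of $\pi_\pm$. Indeed, the terms belonging to each sign together annihilate constants.

*Step 3: the conductivity.* Put $\Theta=1+(C_*/\eta)^2$. Choose a smooth $\gamma_c>0$ that equals $\Theta$ on $E'_\pm$, equals $1$ near $Q_\pm$ and outside $D_{1/4}$, is at least $1$ on $\mathcal U$, and satisfies
$$\int\gamma_c^{-1}\,|\gamma_c-\mathbf 1_{\mathcal U}|^2\,|\nabla v|^2\le\eta^2.\tag{5.4}$$
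This is possible because $\nabla v=0$ almost everywhere on $\bar E_\pm$. Away from these sets, take $\gamma_c$ very small in $D$ and equal to $1$ in $\mathcal U$, with sufficiently thin transition layers.

*Step 4: the estimate.* Let $G_\pm\in H^1_0(\operatorname{int}Q''_\pm)$ solve $L_{\gamma_0}G_\pm=\mu_\pm$. It is nonnegative. Its extension by zero satisfies $L_{\gamma_0}G_\pm=\mu_\pm-\pi_\pm$, where $\pi_\pm\in H^{-1}$ is a probability measure on $\partial Q''_\pm$.

The Newtonian potential of $\pi_\pm-\varpi*\pi_\pm$ belongs to $H^1$. It is supported in $E'_\pm\cap D$, where $\gamma_0$ is constant. Hence, outside $D$, $w_0$ coincides with the $\dot H^1$ solution $w'$ of
$$L_{\gamma_0}w'=I\,\varpi*(\pi_+-\pi_-).$$
By (5.1)–(5.4),
$$\Big|\int\gamma_0\nabla(w'-v)\cdot\nabla\phi\Big|\le4\eta\Big(\int\gamma_0|\nabla\phi|^2\Big)^{1/2}.$$
Taking $\phi=w'-v$ gives $\|\nabla(w_0-V)\|_{L^2(z>1/4)}\le4\eta$. The exterior Sobolev inequality and the mean value property yield $|w_0-V|\le C(D)\eta$ for $z\ge\frac12$. Choose $\eta=\varepsilon_0/C(D)$. ∎

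## 6. Proofs of the main results

### Proof of Theorem 3

Apply Proposition 5.1 with $\gamma_\pm=1$. The function $w$ is $\gamma$-harmonic in the connected set $\mathbb R^n\setminus(Q_+\cup Q_-)$, and vanishes outside $Q$. It is not identically zero in that set, because its flux through a surface closely surrounding $Q_+$ is nonzero. ∎

### Proof of Theorem 1

*The Cantor set.* Let $Q\subset B_0$ be a box with side lengths proportional to $1,2^{-1/n},\dots,2^{-(n-1)/n}$. Bisecting its longest side gives two boxes congruent to $2^{-1/n}Q$. Choose $c>0$ with
$$\lambda:=2^{-1/(n-2)}e^c<2^{-1/n}.$$
Let $Q_\pm$ be the copies of $\lambda Q$ concentric with the two halves. Put $r_k=2^{-k/(n-2)}e^{c\sqrt k}$. Then $r_{k+1}\le\lambda r_k$, and
$$\sum_k2^{-k}r_k^{2-n}<\infty,\qquad\sum_k2^kr_k^{n-p}<\infty\quad\text{for every }p<2.\tag{6.1}$$

Starting from $Q$, define $2^k$ boxes of generation $k$, each congruent to $r_kQ$. The two children of a box are concentric with, and contained in, its copies of $Q_\pm$. Let $\mathcal K$ be the limiting Cantor set. Let $\mu$ be the probability measure that gives mass $2^{-k}$ to each box of generation $k$.

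A ball of radius $r_k$ meets a bounded number of boxes of generation $k$. By (6.1),
$$\sup_x\int|x-x'|^{2-n}\,d\mu(x')<\infty .\tag{6.2}$$

*A conductivity whose solutions are constant on $\mathcal K$.* Fix $N$, and call the boxes of generation $N$ *leaves*. Put $\gamma^N=1$ on the leaves, and work outwards one generation at a time.

In each box, apply a rescaled copy of Proposition 5.1. For $\gamma_\pm$, take the conductivities already built in its children, extended by $1$. For $\mu_\pm$, take the uniform probability density on one leaf in each child.

Later steps do not change the conductivity in this box. Testing against the function $w$ of Proposition 5.1 shows that any function that is $\gamma^N$-harmonic near $Q$ has the same mean on the two chosen leaves. By induction, it has the same mean on all leaves.

The constants in Proposition 5.1 do not depend on the contents of the children. Hence, by scaling and (6.1),
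$$C_0^{-1}\le\gamma^N\le C_0,\qquad\|\nabla\gamma^N\|_{L^p}^p\le C_p^p\sum_k2^kr_k^{n-p}<\infty\quad(p<2).$$
A subsequence converges almost everywhere to a conductivity $\gamma\in\bigcap_{p<2}W^{1,p}(\Omega)$, equal to $1$ outside $Q$.

Let $u$ be $\gamma$-harmonic near $Q$. On a slightly larger box, let $u_N$ be $\gamma^N$-harmonic with the same boundary values as $u$. Along the subsequence,
$$\|\nabla(u_N-u)\|_{L^2}\le C\|(\gamma^N-\gamma)\nabla u\|_{L^2}\to0 .$$
By the De Giorgi–Nash theorem, the $u_N$ are uniformly Hölder continuous on $Q$. So they converge uniformly there, and their oscillation on the union of the leaves tends to zero. We conclude:
$$\text{every function that is }\gamma\text{-harmonic near }Q\text{ is constant on }\mathcal K.\tag{6.3}$$

*The space $\mathcal W$.* Let $f\in L^\infty(\mu)$ with $\int f\,d\mu=0$. By (6.2), $f\mu\in H^{-1}(\Omega)$. Let $w_f\in H^1_0(\Omega)$ solve $L_\gamma w_f=f\mu$. The Green function of $L_\gamma$ is at most $C|x-x'|^{2-n}$ [7], so $w_f$ is bounded, again by (6.2).

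Given $\psi\in C_c^\infty(\Omega\setminus Q)$, let $u\in H^1_0(\Omega)$ solve $L_\gamma u=\psi$. By (6.3),
$$\int\psi\,w_f=\int uf\,d\mu=0 .$$
Thus $w_f=0$ outside $Q$. The map $f\mapsto w_f$ is linear and injective, so its range $\mathcal W$ is infinite-dimensional.

*Equality of the boundary maps.* We use the substitution of [16]. Let $w=w_f$ with $\|w\|_\infty<1$, and put $h=1+w$. Let $u\in H^1(\Omega)$ be $\gamma$-harmonic, and let $u_*$ be its value on $\mathcal K$. Since $u$ is bounded near $Q$, the function
$$\tilde u=u_*+(u-u_*)/h$$
belongs to $H^1(\Omega)$. It equals $u$ outside $Q$, and
$$h^2\gamma\nabla\tilde u=\gamma\big(h\nabla u-(u-u_*)\nabla w\big).$$
For $\phi\in C_c^\infty(\Omega)$,
$$\begin{aligned}\int h^2\gamma\nabla\tilde u\cdot\nabla\phi&=\int\gamma\nabla u\cdot\nabla(h\phi)-\int\gamma\nabla w\cdot\nabla\big((u-u_*)\phi\big)\\&=0-\int(u-u_*)\phi f\,d\mu=0 .\end{aligned}$$
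So $\tilde u$ is $h^2\gamma$-harmonic. Near $\partial\Omega$ it has the same potential and current as $u$. Since $u$ was arbitrary, $\Lambda_{h^2\gamma}=\Lambda_\gamma$. ∎

### Proof of Corollary 2

Take $w=w_f$ with $f=\pm1$ on $\mathcal K\cap Q_\pm$, and put $\gamma_t=(1+tw)^2\gamma$. By Proposition 5.1(1), $\gamma=1$ on an outer collar $U_+$ of $Q_+$. The function $w$ has nonzero flux through this collar, so it is not constant there.

For small $t>0$ we have $|\nabla\gamma_t|+|\nabla\gamma_{-t}|=4t|\nabla w|$ on $U_+$. Everywhere,
$$\nabla\gamma_t+\nabla\gamma_{-t}=2\nabla\gamma+2t^2\nabla(\gamma w^2).$$
Therefore, for small $t>0$,
$$TV(\gamma_t)+TV(\gamma_{-t})\ge2\,TV(\gamma)+4t\int_{U_+}|\nabla w|-Ct^2>2\,TV(\gamma).$$

Let $\sigma_0$ be one of $\gamma_{\pm t}$ with $TV(\sigma_0)>TV(\gamma)$. Take a priori bounds that admit both $\sigma_0$ and $\gamma$. Let $\hat S$ be the set of admissible scalar conductivities of least total variation among those with the same boundary map as $\sigma_0$. By Theorem 1, $\sigma_0\notin\hat S$.

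By [6, Theorem 5.1 and Remark 5.4], the $L^1$ distance from the regularized reconstructions to the compact set $\hat S$ tends to zero with the noise level. They therefore stay at a positive distance from $\sigma_0$. ∎
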